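\documentclass[11pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\D}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mez}{\tfrac{1}{2}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\supp}{\mathrm{supp}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ass}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

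\numberwithin{equation}{section}
\title{The Cauchy Problem for the Einstein Equations with non Lipschitz Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
This paper concerns weak solutions of the Einstein vacuum equations
\begin{equation*}
\Ric(g) = 0
\end{equation*}
in dimension $1+3$, that is, continuous Lorentzian metrics with square
integrable connection. We prove that local uniqueness fails in this class,
even for metrics which are Log-Lipschitz, or which have any prescribed modulus
of continuity weaker than Lipschitz. There is a continuum of finite energy
solutions, arbitrarily close to the flat metric, which coincide for $t \le 0$
and are pairwise non isometric near every point of $\{t=0\}$. This follows
from an approximation theorem: on a slab with compact space-like slices, every
smooth metric with zero scalar curvature and positive definite Ricci tensor is
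a uniform limit of such vacuum metrics.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the local uniqueness of solutions of the Einstein
vacuum equations in dimension $1+3$,
\begin{equation}
\label{maineq}
\Ric(g)_{\alpha\beta} :=
\D_\mu \Gamma^\mu_{\alpha\beta} - \D_\alpha \Gamma^\mu_{\mu\beta}
+ \Gamma^\mu_{\mu\nu}\Gamma^\nu_{\alpha\beta}
- \Gamma^\mu_{\alpha\nu}\Gamma^\nu_{\mu\beta} = 0,
\end{equation}
when the Lorentzian metric $g$, with Christoffel symbols $\Gamma$, is not
Lipschitz continuous. Up to changes of coordinates, \eqref{maineq} is a system
of wave equations whose coefficients are the unknown.

Linear wave equations tolerate some failure of the Lipschitz condition. For
coefficients depending on time, F.~Colombini, E.~De~Giorgi and S.~Spagnolo
(\cite{CGS}) found that the Cauchy problem remains well posed, with a loss of
derivatives, for the Log-Lipschitz modulus of continuity $r(1+|\log r|)$.
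F.~Colombini and N.~Lerner (\cite{CL}) allowed dependence on all the
variables. F.~Colombini and G.~M\'etivier (\cite{CM}) made the theory
invariant under changes of coordinates, and obtained local existence, local
uniqueness and finite speed of propagation; see also \cite{CDFM} for Zygmund
coefficients. Thus scalar waves on a Log-Lipschitz space-time are locally
determined by their past. One can ask whether the same is true of the
space-time itself.

For smooth solutions of \eqref{maineq}, local uniqueness up to isometry goes
back to Y.~Choquet-Bruhat (\cite{FB}). The local theory has been extended to
metrics in $H^s$ with $s>2$ (\cite{KR, ST}), and to metrics with curvature in
$L^2$ (\cite{KRS}). J.~Luk and I.~Rodnianski (\cite{LR1}) allow the connection
to be merely square integrable along two null directions, provided that it has
additional angular derivatives. On the other hand, \eqref{maineq} makes sense
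as soon as $g$ is continuous and belongs to $H^1$ (\cite{GT}). We call such
solutions \emph{weak solutions}. This is the regularity which appears in
D.~Christodoulou's formulation of strong cosmic censorship (\cite{Ch}). To our
knowledge, it was not known whether a weak solution is determined by its past.
We show that it is not, and that no modulus of continuity short of Lipschitz
restores uniqueness.

\begin{ass}
\label{assw}
The function $\omega$ is positive and nondecreasing on $]0,\infty[$, and
$\omega(r)/r \to \infty$ as $r \to 0$.
\end{ass}

We write $\|h\|_\omega$ for the sum of $\sup|h|$ and of the best constant $C$
in $|h(y)-h(y')| \le C\omega(|y-y'|)$.

\begin{theo}[Local non uniqueness]
\label{Th1}
Let $\omega$ satisfy Assumption~\ref{assw} and let $\delta>0$. On
$[-1,1]\times\TT^3$ there is a family $(g_\sigma)_{0\le\sigma\le1}$ of weak
solutions of \eqref{maineq}, for which the slices $\{t=\mathrm{const}\}$ are
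space-like, with the following properties.

i) With $g_{\rm flat}=-dt^2+|dx|^2$, one has
$$
\|g_\sigma-g_{\rm flat}\|_\omega\le\delta,\qquad
\|\D_{t,x} g_\sigma\|_{L^\infty([-1,1];L^2(\TT^3))}\le\delta .
$$

ii) All the $g_\sigma$ coincide for $t\le0$.

iii) If $\sigma\ne\sigma'$, there is no $C^1$ diffeomorphism $\Psi$, from a
neighborhood in $\{t\ge0\}$ of a point of $\{t=0\}$ onto another such
neighborhood, with $\Psi^*g_{\sigma'}=g_\sigma$.
\end{theo}

This is a consequence of the next result, which needs neither symmetry nor
smallness. Its precise form is Theorem~\ref{mainthm}.

\begin{theo}[Approximation]
\label{Th2}
Let $\Sigma$ be a compact $3$-manifold without boundary, and let $g$ be a
smooth Lorentzian metric on $[-T,T]\times\Sigma$ with space-like slices.
Suppose that the scalar curvature of $g$ vanishes and that the quadratic form
$\Ric(g)$ is positive definite. Then, for every $\omega$ satisfying
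Assumption~\ref{assw}, $g$ is the limit for the norm $\|\cdot\|_\omega$ of a
sequence of weak solutions of \eqref{maineq} which is bounded in $H^1$.
\end{theo}

\begin{rem}
Take for $\omega$ the Log-Lipschitz modulus. The operator
$\D_\alpha(|\det g|^{1/2}g^{\alpha\beta}\D_\beta)$ of each metric in
Theorem~\ref{Th1} then satisfies the hypotheses of \cite{CM}, so that its
Cauchy problem has local existence and uniqueness. The failure of uniqueness
is therefore a nonlinear effect.
\end{rem}

\begin{rem}
The common past of the $g_\sigma$ is itself a weak solution. We do not claim
that a smooth solution can branch. We also leave open the uniqueness of
Lipschitz weak solutions.
\end{rem}

The closest earlier work concerns high frequency gravitational waves.
R.~Isaacson (\cite{Is}) and Y.~Choquet-Bruhat (\cite{CB}) showed that they act
on the background as a null dust. The resulting stress tensor is trace free
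and satisfies an energy condition (\cite{Bu, GW}), which explains the
hypotheses of Theorem~\ref{Th2}. G.~Burnett conjectured that high frequency
limits of vacuum metrics solve the Einstein--massless Vlasov system; see
\cite{HL2} for a proof in generalized wave coordinates. Conversely, various
null dust space-times are limits of vacuum ones (\cite{HL1, LR2, To}). These
constructions produce regular solutions, and the dust has to obey a transport
equation. Theorem~\ref{Th2} produces weak solutions and requires no transport
equation. This freedom is the source of non uniqueness.

The proof is a convex integration in the sense of J.~Nash (\cite{Na}) and of
C.~De~Lellis and L.~Sz\'ekelyhidi (\cite{DS}). From fluid mechanics we borrow
the use of periodic families of tubes (\cite{DaS}) and of concentration
(\cite{BV, MS}). Convex integration has been applied to other nonlinear wave
equations in \cite{MQ, QZ}.

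At each step, a part $a^2du\otimes du$ of $\Ric(g)$ is replaced by a
gravitational wave with phase $u$. Since $a$ does not solve the transport
equation, the wave leaves an oscillating error proportional to its amplitude,
which may destroy the positivity of the Ricci tensor. We concentrate the wave
in small packets, and we cover the error with streams of null dust which cross
the packets, modelled on the light beams of \cite{Bo}. In three space
dimensions these streams can be made arbitrarily weak on average. However,
they focus the rays of the wave, and a real phase would develop caustics. The
main point is to turn this focusing into a wave guide: the streams create an
exactly quadratic potential, in which the wave travels as a Gaussian beam (see
\cite{Ra} for such beams).

Section~2 gives the precise form of Theorem~\ref{Th2}. Section~3 sets up the
geometric optics, and Section~4 contains the construction.
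Theorem~\ref{Th1} is deduced in Section~5. The only analytic result taken for
granted is the existence theorem, with its energy estimate, for linear wave
equations with smooth coefficients.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The global in space problem}

Let $\Sigma$ be a compact $3$-manifold without boundary. We set
$M=[-T,T]\times\Sigma$ and $\Sigma_t=\{t\}\times\Sigma$. We fix a Riemannian
product metric $e=dt^2+e_\Sigma$ on $M$. The norm $|\cdot|$, the connection
$D$, the trace $\tr_e$ and all integrals refer to $e$. The norm
$\|\cdot\|_\omega$ is computed in a fixed finite atlas. Inequalities between
symmetric $2$-tensors are inequalities between quadratic forms.

By a \emph{metric} we mean a continuous Lorentzian metric of signature
$(-,+,+,+)$ for which $dt$ is time-like. We say that it has bound $A$ if
\begin{equation}
\label{bound}
|g|\le A,\qquad |g^{-1}|\le A,\qquad -g^{-1}(dt,dt)\ge 1/A .
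\end{equation}

\subsection{Giving sense to the equations}

\begin{lem}
\label{sense}
If a metric $g$ belongs to $H^1$, then $\Ric(g)$ is a well defined
distribution in the interior of $M$. If metrics $g_q$ converge to $g$
uniformly and in $H^1$, then $\Ric(g_q)\to\Ric(g)$ in the sense of
distributions.
\end{lem}

\begin{proof}
In a chart, the Christoffel symbols belong to $L^2$ and converge in $L^2$, so
their products converge in $L^1$. By approximation with smooth metrics, the
expression \eqref{maineq} transforms as a tensor.
\end{proof}

\begin{defi}
A \emph{subsolution} is a smooth metric $g$ such that, at every point,
$$
\Scal(g)=0\qquad\text{and}\qquad \Ric(g)>0 .
$$
\end{defi}

The Friedmann space-times filled with radiation are subsolutions; see
Section~5.1.

\subsection{The main result}

\begin{theo}
\label{mainthm}
Let $g$ be a subsolution with bound $A$. Let $\omega$ satisfy
Assumption~\ref{assw}, let $\delta>0$, and let $\eta$ be a continuous function
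on $[-T,T]$ which is positive for $t\ne0$. There is a metric
$\tilde g\in H^1(M)$ with $\Ric(\tilde g)=0$, such that
\begin{equation}
\label{close}
\|\tilde g-g\|_\omega\le\delta,\qquad
|\tilde g-g|\le\eta(t)\ \text{ on }\Sigma_t ,
\end{equation}
and, for almost all $t$,
\begin{equation}
\label{mainest}
\int_{\Sigma_t}|D(\tilde g-g)|^2\le C_0\int_{\Sigma_t}\tr_e\Ric(g)+\delta .
\end{equation}
The constant $C_0$ depends only on $A$.

Moreover, the restriction of $\tilde g$ to $\{t\le0\}$ can be chosen to depend
only on $A$, $\omega$, $\delta$, $\eta$ and the restriction of $g$ to
$\{t\le0\}$.
\end{theo}

Theorem~\ref{Th2} follows by letting $\delta$ tend to $0$. The two halves of
$M$ will be treated separately. In Sections 3 and 4 we work on
$M_+=[0,T]\times\Sigma$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Geometric optics with two fast scales}

In this section $g$ is a smooth metric on $M_+$. The symbols $\na$,
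$\Box=\na^\mu\na_\mu$, $\tr$, $\sharp$, $\flat$ and $(\cdot,\cdot)_g$ refer to
$g$. We write $\zeta\odot v=\mez(\zeta\otimes v+v\otimes\zeta)$.

\subsection{Adapted coordinates and profiles}

\begin{lem}
\label{coord}
Let $\xi\ne0$ be a null covector at an interior point $y_0$. Near $y_0$ there
are coordinates $(u,s,x^1,x^2)$ such that $du(y_0)=\xi$ and
\begin{equation}
\label{adapt}
L:=(du)^\sharp=\D_s,\qquad
\mez I\le(\gamma^{AB})\le 2I,
\end{equation}
where $\gamma^{AB}=g^{-1}(dx^A,dx^B)$ for $A,B\in\{1,2\}$.
\end{lem}

\begin{proof}
The null vector $\xi^\sharp$ is transversal to the slice through $y_0$. Hence
the eikonal equation $g^{-1}(du,du)=0$ has a local solution with
$du(y_0)=\xi$. The field $L$ does not vanish, and $Lu=0$. Complete $u$ to a
system $(u,x^1,x^2)$ of independent first integrals of $L$, and choose $s$
with $Ls=1$. The covectors $dx^A$ are orthogonal to the null covector $du$,
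and the three are independent. Thus $(\gamma^{AB})$ is positive definite, and
a linear change of $(x^1,x^2)$ makes it the identity at $y_0$.
\end{proof}

We also write $x^0=u$. Note that
\begin{equation}
\label{orth}
g^{-1}(du,dx^a)=0\quad\text{for }a=0,1,2,\qquad ds(L)=1 .
\end{equation}
An \emph{adapted box} is an open coordinate box whose closure lies in the
domain of such coordinates and in the interior of $M_+$.

Let $O$ be a finite union of disjoint open sets, each contained in an adapted
box, whose coordinates we use on it. Fix a compact set $O'\subset O$, and put
$t_0=\inf_O t>0$. A \emph{profile} is a tensor field $f(\eps,y,X,\theta)$ on
$M_+$, smooth in all its arguments, where
$$
0\le\eps\le\eps_0,\qquad X=(X^0,X')\in\RR^3/\ZZ^3,\qquad
\theta\in\RR/2\pi\ZZ ,
$$
which does not depend on $(X,\theta)$ when $y\notin O'$. It defines a tensor
field on $M_+$ by the substitution
\begin{equation}
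\label{subst}
X^a=x^a/\eps,\qquad \theta=u/\eps^2 .
\end{equation}
We use the same letter for both. Under this substitution, $\na$ acts on
profiles as
\begin{equation}
\label{deriv}
\na^y+\eps^{-1}\sum_{a=0}^2 dx^a\otimes\D_{X^a}+\eps^{-2}du\otimes\D_\theta ,
\end{equation}
where $\na^y$ is the covariant derivative at fixed $(X,\theta)$. All
expansions below are identities between profiles, and $O(\eps^j)$ stands for
$\eps^j$ times a profile. Named profiles are independent of $\eps$ unless
otherwise stated. We denote by $\la f\ra$ the mean in $(X,\theta)$, and by
$\la f\ra_\theta$ and $\la f\ra_{X'}$ the partial means. Finally,
$$
\Delta_\gamma=\gamma^{AB}(y)\,\D_{X^A}\D_{X^B}.
$$

\begin{lem}
\label{aver}
If $f$ is a scalar profile, then
$\int_{\Sigma_t}f\to\int_{\Sigma_t}\la f\ra$ as $\eps\to0$, uniformly in $t$.
\end{lem}

\begin{proof}
Since $Lt\ne0$, the functions $(t,u,x^1,x^2)$ are coordinates on each box.
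Expand $f-\la f\ra$, which is supported in $O'$, in a Fourier series in
$(X,\theta)$. After the substitution \eqref{subst}, each term oscillates in
$(u,x^1,x^2)$ with a frequency which tends to infinity. Its integral tends to
$0$ uniformly in $t$, by integration by parts. The series converges absolutely
and uniformly.
\end{proof}

\subsection{Expansion of the Ricci tensor}

Let $G=g+h$ be another metric. The difference of the two connections is
$B^\mu_{\alpha\beta}=G^{\mu\nu}B_{\alpha\beta\nu}$, where
$B_{\alpha\beta\nu}=\mez(\na_\alpha h_{\beta\nu}+\na_\beta h_{\alpha\nu}
-\na_\nu h_{\alpha\beta})$. Therefore
\begin{equation}
\label{ricci}
\Ric(G)=\Ric(g)+\cP_G(\na^2h)+\cQ_G(\na h),
\end{equation}
with
\begin{align*}
\cP_G(\na^2h)_{\alpha\beta}&=\mez G^{\mu\nu}
\big(\na_\mu\na_\alpha h_{\beta\nu}+\na_\mu\na_\beta h_{\alpha\nu}
-\na_\mu\na_\nu h_{\alpha\beta}-\na_\alpha\na_\beta h_{\mu\nu}\big),\\
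\cQ_G(\na h)_{\alpha\beta}&=(\na_\mu G^{\mu\nu})B_{\alpha\beta\nu}
-\mez(\na_\alpha G^{\mu\nu})\na_\beta h_{\mu\nu}
+B^\mu_{\mu\nu}B^\nu_{\alpha\beta}-B^\mu_{\alpha\nu}B^\nu_{\mu\beta}.
\end{align*}
Since $\na G^{-1}=-G^{-1}(\na h)G^{-1}$, the term $\cQ_G$ is quadratic in
$\na h$, with coefficients smooth in $G$. The symbol of $\cP_G$ is
\begin{equation}
\label{symbol}
\begin{gathered}
P_G(\zeta)p:=\cP_G(\zeta\otimes\zeta\otimes p)
=-\mez G^{-1}(\zeta,\zeta)\,p+\zeta\odot w_G(\zeta,p),\\
w_G(\zeta,p)=p(G^{-1}\zeta,\cdot)-\mez(\tr_Gp)\,\zeta .
\end{gathered}
\end{equation}
We omit the subscript of $P$ and $w$ when $G=g$. In particular,
\begin{equation}
\label{trsymb}
\tr P(\zeta)p=p(\zeta^\sharp,\zeta^\sharp)-g^{-1}(\zeta,\zeta)\,\tr\, p .
\end{equation}
The map $p\mapsto w(du,p)$ has a smooth right inverse. Indeed, given a
covector $v$, put $\bar p=2\,ds\odot v-v(L)\,ds\otimes ds$ and
$p=\bar p-\mez(\tr\,\bar p)g$. Then $w(du,p)=\bar p(L,\cdot)=v$.

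On profiles which do not depend on $\theta$ we introduce the operator
$$
P^Xp=\sum_{a,b=0}^2
\cP_g\big(dx^a\otimes dx^b\otimes\D_{X^a}\D_{X^b}p\big).
$$

\begin{lem}
\label{cell}
Let $f(y,X)$ be a scalar profile supported in $O'$.

i) If $\ell$ is a null vector field and $\sum_a dx^a(\ell)\D_{X^a}f=0$, then
$$
P^X(f\,\ell^\flat\otimes\ell^\flat)
=-\mez(\Delta_\gamma f)\,\ell^\flat\otimes\ell^\flat .
$$
For $\ell=L$, so that $\ell^\flat=du$, this holds for every $f$.

ii) One has $\tr P^X(fg)=-3\Delta_\gamma f$.

iii) If $f$ does not depend on $X'$, then
$$
P^X(fg)=-(\D_{X^0}^2f)\,du\otimes du,\qquad
\tr P^X(f\,ds\otimes ds)=\D_{X^0}^2f .
$$
\end{lem}

\begin{proof}
On a Fourier mode $\exp(2\pi i\,n\cdot X)$, the operator $P^X$ acts as
$-4\pi^2P(\zeta)$ with $\zeta=\sum n_adx^a$. By \eqref{orth},
$g^{-1}(\zeta,\zeta)=\gamma^{AB}n_An_B$. In case i), only modes with
$\zeta(\ell)=0$ occur, and for these $w(\zeta,\ell^\flat\otimes\ell^\flat)=0$.
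Statement ii) follows from \eqref{trsymb}. In case iii), $\zeta$ is a multiple
of $du$; we have $P(du)g=-du\otimes du$ and $\tr P(du)(ds\otimes ds)=1$.
\end{proof}

\begin{prop}
\label{wkb}
Let $h_0(y,X)$ and $k(y,X,\theta)$ be symmetric profiles supported in $O'$,
with
\begin{equation}
\label{TT}
\la k\ra_\theta=0,\qquad k(L,\cdot)=0,\qquad \tr\, k=0 .
\end{equation}
There are profiles $k_3$ and $k_4$, supported in $O'$, such that
$$
G=g+\eps^2(h_0+k)+\eps^3k_3+\eps^4k_4
$$
satisfies
\begin{equation}
\label{expan}
\Ric(G)=\Ric(g)+P^Xh_0
-\tfrac14\big\la(\D_\theta k,\D_\theta k)_g\big\ra_\theta\,du\otimes du
-\mez\cS k+O(\eps),
\end{equation}
where
\begin{equation}
\label{defS}
\cS k=(2\na^y_L+\Box u)\D_\theta k+\Delta_\gamma k-h_0(L,L)\,\D_\theta^2k .
\end{equation}
\end{prop}

\begin{proof}
Put $h=G-g$. Whatever $k_3$ and $k_4$ are, \eqref{deriv} gives
\begin{equation}
\label{sizes}
\na h=du\otimes\D_\theta k+O(\eps),\qquad
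\na^2h=\eps^{-2}du\otimes du\otimes\D_\theta^2k+O(\eps^{-1}).
\end{equation}

{\bf a)} We first compute the nonlinear terms in \eqref{ricci}. In
$\cQ_g(du\otimes\D_\theta k)$, every term in which $du$ is contracted
vanishes, by \eqref{TT} and because $du$ is null. So does every term
containing $\tr\,\D_\theta k$. What remains comes from the second and the
fourth terms of $\cQ$, with coefficients $\mez$ and $-\frac14$. Hence
$$
\cQ_G(\na h)=\tfrac14(\D_\theta k,\D_\theta k)_g\,du\otimes du+O(\eps).
$$
Next, $G^{-1}=g^{-1}-\eps^2(h_0+k)^{\sharp\sharp}+O(\eps^3)$. By
\eqref{symbol}, \eqref{sizes} and \eqref{TT},
$$
(\cP_G-\cP_g)(\na^2h)=\mez h_0(L,L)\,\D_\theta^2k+du\odot v+O(\eps),
$$
where
$$
v=-\D_\theta^2k\big(h_0(L,\cdot)^\sharp,\cdot\big)
+\mez(h_0+k,\D_\theta^2k)_g\,du .
$$
Integration by parts in $\theta$ gives
$\la v\ra_\theta=-\mez\la(\D_\theta k,\D_\theta k)_g\ra_\theta\,du$. Thus the
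nonlinear terms add up to
\begin{equation}
\label{nonlin}
\mez h_0(L,L)\,\D_\theta^2k
-\tfrac14\big\la(\D_\theta k,\D_\theta k)_g\big\ra_\theta\,du\otimes du
+du\odot v_1+O(\eps),
\end{equation}
where $\la v_1\ra_\theta=0$ and $v_1$ does not depend on $k_3$ or $k_4$.

\medbreak
{\bf b)} Consider now the linear term $\cP_g(\na^2h)$. The contribution of
$\eps^2h_0$ is $P^Xh_0+O(\eps)$. For $p=\eps^2k+\eps^3k_3$, commuting
covariant derivatives yields
$$
\cP_g(\na^2p)=-\mez\Box p+\na\odot\Theta+O(\eps^2),\qquad
\Theta=\mathrm{div}\,p-\mez d(\tr\, p).
$$
By \eqref{orth}, there are no terms of order $\eps^{-4}$ or $\eps^{-3}$ in the
action of $\Box$ on profiles. Hence
$$
\Box p=(2\na^y_L+\Box u)\D_\theta k+\Delta_\gamma k+O(\eps).
$$
Since $w(du,\D_\theta k)=0$, we also have
$$
\Theta=\eps\Big(\sum_a w(dx^a,\D_{X^a}k)+w(du,\D_\theta k_3)\Big)+O(\eps^2).
$$
The sum over $a$ has mean zero in $\theta$. Using the right inverse of
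$w(du,\cdot)$ and integrating in $\theta$, we choose $k_3$ so that the
parenthesis vanishes. Then $\Theta=\eps^2\Theta_2+O(\eps^3)$, and
$$
\na\odot\Theta=du\odot\D_\theta\Theta_2+O(\eps).
$$

{\bf c)} The contribution of $\eps^4k_4$ is
$du\odot w(du,\D_\theta^2k_4)+O(\eps)$. The covector $v_1+\D_\theta\Theta_2$
has mean zero in $\theta$, so we can choose $k_4$ with
$$
w(du,\D_\theta^2k_4)=-v_1-\D_\theta\Theta_2 .
$$
Adding the linear terms to \eqref{nonlin} gives \eqref{expan}.
\end{proof}

\subsection{Restoring the scalar curvature}

We use the formula
\begin{equation}
\label{conf}
\Scal(\Omega^2G)=\Omega^{-3}Y(G,\Omega),\qquad
Y(G,\Omega):=\Scal(G)\,\Omega-6\,\Box_G\Omega .
\end{equation}
Recall also that $\Ric(\Omega^2G)-\Ric(G)$ is a linear combination, with
coefficients depending on $G$ only, of the components of the $G$-Hessian of
$\log\Omega$ and of $d\log\Omega\otimes d\log\Omega$.

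\begin{prop}
\label{scal}
Suppose that $\Scal(g)=0$. Let $G$ be as in Proposition~\ref{wkb}, and suppose
that $\Ric(G)=S+O(\eps)$ for a profile $S$ with $\tr\, S=0$. For small $\eps$
there is a smooth metric $g_\eps$, equal to $g$ for $t\le t_0$, such that
$\Scal(g_\eps)=0$ and
\begin{equation}
\label{scalest}
|g_\eps-g|+|D(g_\eps-g)-du\otimes\D_\theta k|+|\Ric(g_\eps)-S|\le C\eps
\quad\text{on }M_+ .
\end{equation}
\end{prop}

\begin{proof}
We construct, for each $j\ge1$, a metric $G_j$ and a function $\Omega_j$ such
that
\begin{equation}
\label{induc}
G_j=G+O(\eps^3),\quad \Ric(G_j)=S+O(\eps),\quad Y(G_j,\Omega_j)=O(\eps^j).
\end{equation}
Here $G_j=g$ outside $O'$, and $\Omega_j=1+\sum_{1\le i<j}\eps^i\vp_i(y)$,
where the $\vp_i$ are smooth and vanish for $t\le t_0$. The estimates
\eqref{sizes} then hold for $G_j-g$, and $\Scal(G_j)=O(\eps)$.

We start from $G_1=G$ and $\Omega_1=1$. Suppose that
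$Y(G_j,\Omega_j)=\eps^jf+O(\eps^{j+1})$. The profile $f$ vanishes for
$t\le t_0$. We remove it in three steps.

\medbreak
{\bf a)} For $G_j$ we have
$G_j^{\alpha\beta}B^\mu_{\alpha\beta}=w(du,\D_\theta k)^\mu+O(\eps)=O(\eps)$.
Thus $\Box_{G_j}\vp=\Box\vp+O(\eps)$ for every smooth function $\vp(y)$. Let
$\vp_j$ be the solution of
$$
6\,\Box\vp_j=\la f\ra,\qquad \vp_j=0\ \text{ for }t\le t_0 .
$$
Adding $\eps^j\vp_j$ to $\Omega_j$ replaces $f$ by $f-\la f\ra$. We may
therefore assume that $\la f\ra=0$. In particular, $f$ is supported in $O'$.

\medbreak
{\bf b)} Add $\eps^{j+2}p(y,X)$ to $G_j$. By \eqref{ricci} and \eqref{sizes},
the Ricci tensor changes by
$$
\eps^j\big(P^Xp+p*\D_\theta^2k\big)+O(\eps^{j+1}).
$$
The bilinear term $p*\D_\theta^2k$ comes from the variation of the
coefficients of $\cP_G$, and it has mean zero in $\theta$. The term
$\Box_{G_j}\Omega_j$ changes by $O(\eps^{j+1})$. Take
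$p=p_1(y,X)\,g+p_2(y,X^0)\,ds\otimes ds$. By Lemma~\ref{cell},
$$
\tr P^Xp=-3\Delta_\gamma p_1+\D_{X^0}^2p_2 .
$$
Since $\la f\ra=0$, we can solve $\tr P^Xp=-\la f\ra_\theta$: the function
$p_2$ takes care of the mean in $X'$, and $p_1$ of the rest. The new $f$
satisfies $\la f\ra_\theta=0$.

\medbreak
{\bf c)} Add $\eps^{j+4}p_3(y,X,\theta)\,ds\otimes ds$ to $G_j$. The Ricci
tensor changes by
$\eps^j(\D_\theta^2p_3)P(du)(ds\otimes ds)+O(\eps^{j+1})$. By \eqref{trsymb},
$Y$ changes by $\eps^j\D_\theta^2p_3+O(\eps^{j+1})$. Solving
$\D_\theta^2p_3=-f$ gives \eqref{induc} at rank $j+1$.

\medbreak
{\bf d)} Put $H=G_9$, and let $\vp$ be the solution of the linear equation
$$
6\,\Box_H\vp-\Scal(H)\,\vp=Y(H,\Omega_9),\qquad \vp=0\ \text{ for }t\le t_0 .
$$
Then $Y(H,\Omega_9+\vp)=0$. By \eqref{deriv}, \eqref{sizes} and \eqref{induc},
for $i\ge0$ we have
$$
|D^{i+1}H|+|D^i\Scal(H)|\le C_i\eps^{-2i},\qquad
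|D^iY(H,\Omega_9)|\le C_i\eps^{9-2i}.
$$
In particular, $H$ is Lipschitz and $dt$ is time-like, both uniformly in
$\eps$. The basic energy estimate for $\Box_H$ thus holds with a constant
independent of $\eps$. Let $N_i(t)$ be the sum of the $L^2(\Sigma_t)$ norms of
the space-time derivatives of $\vp$ of order at most $i+1$. Differentiating
the equation up to $i$ times, we obtain
$$
N_i(t)\le C_i\int_0^t\Big(\sum_{l=0}^i\eps^{-2l}N_{i-l}(t')
+\eps^{9-2i}\Big)dt' .
$$
By Gronwall's lemma and induction on $i$, $N_i\le C_i\eps^{9-2i}$. For $i=4$,
the embedding $H^5(M_+)\subset C^2(M_+)$ gives $\|\vp\|_{C^2}\le C\eps$.

Hence $\Omega=\Omega_9+\vp$ satisfies $\|\Omega-1\|_{C^2}\le C\eps$. The
metric $g_\eps=\Omega^2H$ has zero scalar curvature by \eqref{conf}. The
Christoffel symbols of $H$ are bounded, so
$|\Ric(g_\eps)-\Ric(H)|\le C\eps$. Now \eqref{scalest} follows from
\eqref{sizes} and \eqref{induc}.
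\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proof of the main result}

\subsection{The main step}

\begin{prop}
\label{step}
Let $g$ be a subsolution on $M_+$ with bound $2A$. Let $O$ be as in
Section~3.1, and let $a\in C_0^\infty(O)$ be a real function such that
\begin{equation}
\label{room}
\Ric(g)-a^2du\otimes du>0\quad\text{on }M_+ .
\end{equation}
There are profiles $W$ and $R$ with
\begin{equation}
\label{means}
\la W\ra=0,\qquad \la R\ra=0,\qquad \la|W|^2\ra\le C_0\,a^2|du|^2 ,
\end{equation}
and, for all small $\eps$, subsolutions $g_\eps$ equal to $g$ for $t\le t_0$,
such that
\begin{equation}
\label{stepest}
\begin{aligned}
|g_\eps-g|&+|D(g_\eps-g)-W|\\
&+\big|\Ric(g_\eps)-\Ric(g)+a^2du\otimes du-R\big|\le C\eps .
\end{aligned}
\end{equation}
The constant $C$ is independent of $\eps$, and $C_0$ depends only on $A$.
\end{prop}

Fix $\chi\in C_0^\infty(O)$ with $0\le\chi\le1$ and $\chi=1$ near $\supp\, a$,
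and take $O'=\supp\,\chi$. The profiles will depend on a large integer $N$,
which is chosen before $\eps$.

\medbreak
\noindent\textbf{Notations.} In Sections 4.2 and 4.3, the positive constants
$C$ and $c$ may depend on $g$, $a$, $\chi$ and the coordinates, but not on
$N$. With $(\gamma_{AB})$ the inverse of $(\gamma^{AB})$, we put
$$
\rho=|X'|_y=\big(\gamma_{AB}(y)X^AX^B\big)^{1/2}.
$$
On functions of $\rho$, the operator $\Delta_\gamma$ acts as
$\rho^{-1}\D_\rho\,\rho\,\D_\rho$. By \eqref{adapt}, the set $\{\rho\le1/4\}$
lies inside the square $]-\frac12,\frac12[^2$, so that functions supported in
it extend periodically. The wave will be supported in the set of packets
$$
\cZ=\big\{(y,X)\ :\ y\in\supp\, a,\ \ |X^0|\le N^{-6},\ \
\rho\le N^{-6}\big\},
$$
where $X$ is taken modulo $\ZZ^3$.

\subsection{The wave guide}

\begin{lem}
\label{guide}
For $N$ large there is a profile $h_1(y,X)$, supported in $O'$, such that
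$R_1:=P^Xh_1$ is trace free and
\begin{equation}
\label{R1}
R_1\ge-CN^{-2}e\ \text{ everywhere},\qquad
R_1\ge cN^{10}e\ \text{ on }\cZ .
\end{equation}
Moreover, there is a function $U(y,X^0)$, defined and smooth for $y$ in each
box and $|X^0|<1/2$, such that
\begin{equation}
\label{harm}
h_1(L,L)=U(y,X^0)-N^{10}\rho^2\quad\text{on }\cZ .
\end{equation}
\end{lem}

\begin{proof}
{\bf a)} Let $\cV=\{(0,0),(\pm1,0),(0,\pm1)\}$. For $v\in\cV$ put
$$
\ell_v=Z_v-\mez g(Z_v,Z_v)\,\D_s,\qquad Z_v=\D_u+v^A\D_{x^A}.
$$
Since $g(\D_s,\cdot)=du$, the vector $\ell_v$ is null and $g(\ell_v,L)=1$. For
$v=(1,0)$ we have
$$
\ell_v+\ell_{-v}-2\ell_{(0,0)}=-g(\D_{x^1},\D_{x^1})\,\D_s .
$$
The coefficient is not zero, because $\D_{x^1}$ is orthogonal to $L$ and not
parallel to it. Hence the $\ell_v$ span the tangent space, and on $O'$
\begin{equation}
\label{span}
\sum_{v\in\cV}\ell_v^\flat\otimes\ell_v^\flat\ge c\,e .
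\end{equation}

{\bf b)} Fix smooth functions $\chi_1$ and $\chi_2$ on $[0,\infty[$ as
follows. The function $\chi_1$ is bounded and nondecreasing, with
$\chi_1(r)=r^2$ for $r\le4$. The function $\chi_2$ is nonnegative, equal to
$1$ on $[0,1/8]$ and to $0$ on $[1/4,\infty[$. Define
$$
F(y,X')=\tfrac25N^{-2}\int_\rho^\infty\chi_1(N^6r)\,\chi_2(r)\,\frac{dr}{r},
$$
and extend it periodically in $X'$. Then
$$
-\Delta_\gamma F=\tfrac25N^{-2}\rho^{-1}
\D_\rho\big(\chi_1(N^6\rho)\chi_2(\rho)\big)\ge-CN^{-2}.
$$
For $\rho\le4N^{-6}$ we have, with a constant $F_0$,
\begin{equation}
\label{quad}
F=F_0-\tfrac15N^{10}\rho^2,\qquad -\Delta_\gamma F=\tfrac45N^{10}.
\end{equation}
In particular, $F$ is smooth.

\medbreak
{\bf c)} Put
$$
h_1=\chi(y)\sum_{v\in\cV}F(y,X'-vX^0)\ \ell_v^\flat\otimes\ell_v^\flat .
$$
This is periodic in $X$ because $\cV\subset\ZZ^2$. Since
$dx^0(\ell_v)=1$ and $dx^A(\ell_v)=v^A$, Lemma~\ref{cell}~i) applies to each
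term, and
$$
R_1=-\mez\chi\sum_{v\in\cV}(\Delta_\gamma F)(y,X'-vX^0)\
\ell_v^\flat\otimes\ell_v^\flat .
$$
This tensor is trace free and satisfies the first bound in \eqref{R1}. On
$\cZ$ we have $\chi=1$ and $|X'-vX^0|_y\le4N^{-6}$ for all $v\in\cV$. The
second bound follows from \eqref{quad} and \eqref{span}. Finally, $\cV$ has
five elements whose sum is zero. So \eqref{quad} gives \eqref{harm} with
$$
U=5F_0-\tfrac15N^{10}(X^0)^2\sum_{v\in\cV}|v|_y^2 . \qedhere
$$
\end{proof}

\subsection{The beam}

\begin{lem}
\label{beam}
For $N$ large there are profiles $k(y,X,\theta)$ and $h_2(y,X)$, supported in
$O'$, with the following properties.

i) The profile $k$ satisfies \eqref{TT}, and
$\la|\D_\theta k|^2\ra\le C_0a^2$, where $C_0$ depends only on $A$.

ii) One has $h_2(L,L)=0$ and
$$
P^Xh_2-\tfrac14\big\la(\D_\theta k,\D_\theta k)_g\big\ra_\theta\,du\otimes du
=-a^2du\otimes du .
$$

iii) For $h_0=h_1+h_2$, the profile $\cS k$ defined by \eqref{defS} vanishes
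when $(y,X)\notin\cZ$, and $|\cS k|\le CN^{19/2}$.
\end{lem}

\begin{proof}
{\bf a)} On each box let $m^1,m^2$ be a smooth $g$-orthonormal frame of the
covectors orthogonal to $du$ and $dt$. Put
$$
\Pi=m^1\otimes m^1-m^2\otimes m^2 .
$$
Then $\Pi(L,\cdot)=0$, $\tr\,\Pi=0$ and $(\Pi,\Pi)_g=2$. The form $g^{-1}$ is
positive definite on the orthogonal of $dt$, uniformly for metrics with bound
$2A$. Hence $|\Pi|$ is bounded in terms of $A$ only.

\medbreak
{\bf b)} Let $\chi_0\in C_0^\infty(]-1,1[)$ be real and equal to $1$ on
$[-\frac12,\frac12]$. Define
$$
\phi(y,X)=c_N\,(\det\gamma_{AB})^{1/4}\,\chi_0(N^6X^0)\,\chi_0(N^6\rho)\,
\exp\big(-\mez N^{13}\rho^2\big),
$$
extended periodically in $X$. The mean of $\phi^2$ does not depend on $y$, and
is comparable to $c_N^2N^{-6}N^{-13}$. We choose $c_N>0$ so that
$\la\phi^2\ra=1$. Then $c_N\le CN^{19/2}$.

We have $|\D_s\rho|\le C\rho$, and $r\exp(-r/2)$ is bounded for $r\ge0$. It
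follows that
\begin{equation}
\label{phi1}
|\phi|+|\D_s\phi|\le CN^{19/2}.
\end{equation}
The Gaussian factor is annihilated by
$N^{-8}\Delta_\gamma-N^{18}\rho^2+2N^5$. Where $\chi_0(N^6\rho)$ is not
locally constant, we have $\rho\ge\frac12N^{-6}$ and the Gaussian is at most
$\exp(-N/8)$. Therefore
\begin{equation}
\label{phi2}
\big|N^{-8}\Delta_\gamma\phi-N^{18}\rho^2\phi+2N^5\phi\big|\le C .
\end{equation}

{\bf c)} On each box, for $|X^0|<1/2$, let $\psi(y,X^0)$ be a smooth solution
of
\begin{equation}
\label{phase}
2\,\D_s\psi=N^8U-2N^5 .
\end{equation}
Define
$$
k=2N^{-8}a\,\phi\,\cos(N^8\theta+\psi)\,\Pi .
$$
Only the values of $\psi$ for $|X^0|\le N^{-6}$ are used, so $k$ is a smooth
periodic profile. It satisfies \eqref{TT}, and
$$
\la|\D_\theta k|^2\ra=2a^2|\Pi|^2,\qquad
\tfrac14\big\la(\D_\theta k,\D_\theta k)_g\big\ra_\theta=a^2\phi^2 .
$$
This proves i).

\medbreak
{\bf d)} Let $H_1(y,X)$ and $H_2(y,X^0)$ be the solutions, with mean zero in
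$X'$ and in $X^0$ respectively, of
$$
-\mez\Delta_\gamma H_1=a^2\big(\phi^2-\la\phi^2\ra_{X'}\big),\qquad
-\D_{X^0}^2H_2=a^2\big(\la\phi^2\ra_{X'}-1\big).
$$
Put $h_2=H_1\,du\otimes du+H_2\,g$. Then $h_2(L,L)=0$. By Lemma~\ref{cell},
$P^Xh_2=a^2(\phi^2-1)\,du\otimes du$. This proves ii).

\medbreak
{\bf e)} The profile $k$ is supported in $\cZ$, and so is $\cS k$. On $\cZ$,
$h_0(L,L)$ is given by \eqref{harm}. Since $\psi$ does not depend on $X'$, we
find
\begin{align*}
\cS k={}&-2\sin(N^8\theta+\psi)\,(2\na^y_L+\Box u)(a\phi\Pi)\\
&+2a\cos(N^8\theta+\psi)
\Big(N^{-8}\Delta_\gamma\phi-N^{18}\rho^2\phi+(N^8U-2\D_s\psi)\phi\Big)\Pi .
\end{align*}
The first line is at most $CN^{19/2}$ by \eqref{phi1}. The second is bounded,
by \eqref{phase} and \eqref{phi2}. This proves iii).
\end{proof}

\subsection{Proof of Proposition~\ref{step}}

Apply Proposition~\ref{wkb} to $h_0=h_1+h_2$ and $k$. By Lemmas~\ref{guide}
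and \ref{beam}, we obtain $\Ric(G)=S+O(\eps)$ with
$$
S=\Ric(g)-a^2du\otimes du+R,\qquad R=R_1-\mez\cS k .
$$
The operator $\cS$ commutes with the trace, so $\tr\,\cS k=0$. Hence
$\tr\, S=0$. Moreover $\la R\ra=0$, because $R_1$ is a sum of derivatives in
$X$ and $\la\cS k\ra_\theta=0$.

On $\cZ$ we have $R\ge(cN^{10}-CN^{19/2})e$, which is positive for $N$ large.
Outside $\cZ$ we have $R=R_1\ge-CN^{-2}e$. By \eqref{room} and the compactness
of $M_+$, we can therefore fix $N$ so large that $S\ge c'e$ for some $c'>0$
and all $(y,X,\theta)$.

Proposition~\ref{scal} now provides metrics $g_\eps$ with zero scalar
curvature, equal to $g$ for $t\le t_0$, which satisfy \eqref{stepest} with
$W=du\otimes\D_\theta k$. For small $\eps$ we have $\Ric(g_\eps)\ge\mez c'e$,
so $g_\eps$ is a subsolution. The remaining properties in \eqref{means} follow
from Lemma~\ref{beam}~i). \qed

\subsection{Proof of Theorem~\ref{mainthm}}

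The following algebraic fact shows that a fixed fraction of the Ricci tensor
can be removed at each step.

\begin{lem}
\label{alg}
Let $S>0$ be a symmetric $2$-tensor at a point, with $\tr_gS=0$. There is a
null covector $\xi$ such that $S-\xi\otimes\xi>0$ and
$|\xi|^2\ge\frac18\tr_eS$.
\end{lem}

\begin{proof}
By simultaneous diagonalization, $S=\sum_{i=1}^4\alpha^i\otimes\alpha^i$ with
covectors $\alpha^i$ which are pairwise orthogonal for $g^{-1}$. Let
$(O_{ji})$ be an orthogonal $4\times4$ matrix with entries $\pm\frac12$, and
put $\xi^j=\sum_iO_{ji}\alpha^i$. Then $S=\sum_j\xi^j\otimes\xi^j$ and
$g^{-1}(\xi^j,\xi^j)=\frac14\tr_gS=0$. Take $\xi=\xi^j/\sqrt2$, where $|\xi^j|$
is maximal.
\end{proof}

We construct subsolutions $g_q$ on $M_+$, starting from $g_0=g$. Decreasing
$\delta$, we may assume that every symmetric tensor within uniform distance
$\delta$ of $g$ is a metric with bound $2A$. Put
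$$
E_q(t)=\int_{\Sigma_t}\tr_e\Ric(g_q),\quad
J_q(t)=\int_{\Sigma_t}|D(g_q-g)|^2,\quad
\cE_q=\int_0^TE_q(t)\,dt .
$$
Since $\Ric(g_q)>0$, we have $\cE_q>0$ and $\|\Ric(g_q)\|_{L^1}\le\cE_q$.

\medbreak
{\bf a)} Suppose that $g_q$ is known. By Lemmas~\ref{alg} and \ref{coord},
each interior point lies in a box adapted to $g_q$ on which
$$
\Ric(g_q)-du\otimes du>0,\qquad |du|^2\ge\tfrac19\tr_e\Ric(g_q).
$$
Choose finitely many of these boxes, whose union carries more than $99/100$ of
the integral $\cE_q$. Remove from each box the closures of the preceding ones.
This changes the union by a null set, and yields a set $O$ as in Section~3.1.
We can then choose $a\in C_0^\infty(O)$, with $0\le a\le1$, such that
$I(t)=\int_{\Sigma_t}a^2|du|^2$ satisfies
\begin{equation}
\label{frac}
\tfrac1{10}\,\cE_q\le\int_0^TI(t)\,dt\le\cE_q .
\end{equation}
Condition \eqref{room} holds. Let $g_{q+1}$ be the subsolution $g_\eps$ given
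by Proposition~\ref{step}, with $\eps$ to be chosen.

\medbreak
{\bf b)} By \eqref{means}, \eqref{stepest} and Lemma~\ref{aver}, we have as
$\eps\to0$, uniformly in $t$,
\begin{gather*}
E_{q+1}=E_q-I+o(1),\qquad J_{q+1}\le J_q+C_0I+o(1),\\
\int_{\Sigma_t}|D(g_{q+1}-g_q)|^2\le C_0I+o(1).
\end{gather*}
In the second relation, the cross term between $D(g_q-g)$ and $W$ tends to $0$
because $\la W\ra=0$.

Next, $g_{q+1}-g_q$ is at most $C\eps$, and its Lipschitz constant is bounded
independently of $\eps$. Its oscillation at distance $r$ is therefore at most
$C\min\{\eps,r\}$. By Assumption~\ref{assw},
$$
\|g_{q+1}-g_q\|_\omega\le C\eps+C\sup_{0<r\le\eps}\frac{r}{\omega(r)}
\longrightarrow0 .
$$
Finally, $g_{q+1}-g_q$ vanishes for $t\le t_0$, and $\eta$ has a positive
lower bound on $[t_0,T]$. Using \eqref{frac}, we can thus fix $\eps$ so that
\begin{gather}
\label{it1}
\cE_{q+1}\le\tfrac{19}{20}\,\cE_q,\qquad
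\|D(g_{q+1}-g_q)\|_{L^2}^2\le2C_0\,\cE_q,\\
\label{it2}
\|g_{q+1}-g_q\|_\omega\le2^{-q-2}\delta,\qquad
|g_{q+1}-g_q|\le2^{-q-1}\eta(t),\\
\label{it3}
J_{q+1}+C_0E_{q+1}\le J_q+C_0E_q+2^{-q-1}\delta .
\end{gather}
By \eqref{it2}, $g_{q+1}$ still has bound $2A$, and the induction continues.

\medbreak
{\bf c)} Perform the same construction on $[-T,0]\times\Sigma$, after
reversing time. It uses only the restriction of $g$ to that set. Each $g_q$
coincides with $g$ near $\{t=0\}$, so the two halves fit together into a
smooth metric on $M$, which we still call $g_q$.

By \eqref{it1} and \eqref{it2}, the sequence $g_q$ converges in $H^1(M)$ and
for the norm $\|\cdot\|_\omega$ to a metric $\tilde g$ which satisfies
\eqref{close}. Moreover $\Ric(g_q)\to0$ in $L^1(M)$. By Lemma~\ref{sense},
$\Ric(\tilde g)=0$ in the whole interior of $M$, including across $\{t=0\}$.
Summing \eqref{it3} gives $J_q\le C_0E_0+\delta$, and \eqref{mainest} follows
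in the limit. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Local results}

We now take $M=[-1,1]\times\TT^3$, with $e$ the Euclidean metric. Subsolutions
are not determined by their past, and Theorem~\ref{mainthm} allows us to
follow each of them very closely near $\{t=0\}$.

\subsection{A family of subsolutions}

Consider metrics of the form
\begin{equation}
\label{bianchi}
-dt^2+z(t)\Big(\exp(2b(t))\,dx_1^2+\exp(-2b(t))\,dx_2^2+dx_3^2\Big).
\end{equation}
For a metric $-dt^2+\sum a_i(t)^2dx_i^2$, with $H_i=\dot a_i/a_i$, the scalar
curvature is $2\sum\dot H_i+\sum H_i^2+(\sum H_i)^2$. For \eqref{bianchi} this
gives
$$
\Scal=3\,\ddot z/z+2\,\dot b^2 .
$$
When $b=0$ and $z=1+\kappa t$, with $0<\kappa\le1/2$, we obtain a Friedmann
metric with
$$
\Ric=\frac{\kappa^2}{4z^2}\big(3\,dt^2+z\,|dx|^2\big)>0 .
$$

Let $b_0(t)=\nu\exp(-1/t)$ for $t>0$, and $b_0(t)=0$ for $t\le0$, where
$\nu>0$. For $0\le\sigma\le1$, let $\bar g_\sigma$ be the metric
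\eqref{bianchi} with $b=\sigma b_0$ and $z=z_\sigma$, where
\begin{equation}
\label{ode}
\ddot z_\sigma+\tfrac23\sigma^2\dot b_0^2\,z_\sigma=0,\qquad
z_\sigma=1+\kappa t\ \text{ for }t\le0 .
\end{equation}
If $\nu$ is small enough, depending on $\kappa$, then $z_\sigma\ge1/2$ and all
the $\bar g_\sigma$ are subsolutions. They coincide for $t\le0$. As $\kappa$
and $\nu$ tend to $0$, they converge to $g_{\rm flat}$ in $C^2$, uniformly in
$\sigma$.

These metrics are distinguished by their volume. The volume of
$[0,\tau]\times B$ for $\bar g_\sigma$ is $|B|\,V_\sigma(\tau)$, where
$V_\sigma(\tau)=\int_0^\tau z_\sigma^{3/2}dt$.

\begin{lem}
\label{vol}
If $\sigma<\sigma'$, there is $c>0$ such that, for $0<\tau\le1$,
$$
V_\sigma(\tau)-V_{\sigma'}(\tau)\ge c\,\tau^3\exp(-4/\tau).
$$
\end{lem}

\begin{proof}
By \eqref{ode},
$$
\frac{d}{dt}\Big(\frac{z_\sigma}{z_{\sigma'}}\Big)
=\frac{2(\sigma'^2-\sigma^2)}{3z_{\sigma'}^2}
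\int_0^t\dot b_0^2\,z_\sigma z_{\sigma'}\,dt' \ge 0 .
$$
On $[\tau/2,\tau]$ we have $\dot b_0^2\ge\nu^2\exp(-4/\tau)$. Two more
integrations give the result.
\end{proof}

\subsection{Local non uniqueness}

We finish with the proof of Theorem~\ref{Th1}. Apply Theorem~\ref{mainthm} to
each $\bar g_\sigma$, with $\eta(t)=\exp(-1/t^2)$, with a common bound $A$,
and with a sufficiently small constant in place of $\delta$. We make the same
choice on $\{t\le0\}$ for all $\sigma$, and we call $g_\sigma$ the resulting
weak solution. Then ii) holds. Property i) follows from \eqref{close} and
\eqref{mainest} when $\kappa$ and $\nu$ are small.

Suppose that iii) fails for some $\Psi$. Replacing $\Psi$ by its inverse if
necessary, we may assume that $\sigma<\sigma'$. Write $\Psi(t,x)=(t',x')$. As
a diffeomorphism of manifolds with boundary, $\Psi$ maps $\{t=0\}$ into
$\{t'=0\}$. After shrinking the neighborhoods, the derivatives of $\Psi$ and
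$\Psi^{-1}$ are bounded, $\D_tt'>0$, and $t'$ is comparable to $t$.

Call a quantity \emph{negligible} if it is $O(\exp(-c/\tau^2))$ as $\tau\to0$,
for some $c>0$. For $0\le t\le\tau$, the differences $g_\sigma-\bar g_\sigma$
at $(t,x)$ and $g_{\sigma'}-\bar g_{\sigma'}$ at $(t',x')$ are negligible. The
identity $g_{\sigma'}(\D_t\Psi,\D_t\Psi)=g_\sigma(\D_t,\D_t)$ and the form
\eqref{bianchi} then give
\begin{equation}
\label{vert}
\D_tt'\ge1+c\,|\D_tx'|^2-r(\tau),
\end{equation}
with $c>0$ and $r$ negligible. Integrating, we get $t'\ge t-\tau r(\tau)$. The
same argument applied to $\Psi^{-1}$ gives the opposite inequality, up to a
negligible error. Thus $t'-t$ is negligible. Integrating \eqref{vert} again,
we see that $\int_0^t|\D_tx'|^2$ is negligible. By the Cauchy--Schwarz
inequality, so is $x'(t,x)-x'(0,x)$.

On $\{t=0\}$ both metrics induce $|dx|^2$, so that $x'(0,\cdot)$ preserves
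Euclidean lengths. It maps a fixed small ball $B$, centered at the base point,
into a ball $B'$ of the same radius. Therefore $\Psi([0,\tau]\times B)$ is
contained in a negligible neighborhood of $[0,\tau]\times B'$. Since $\Psi$
preserves volume,
$$
|B|\,V_\sigma(\tau)\le|B|\,V_{\sigma'}(\tau)+\tilde r(\tau),
$$
with $\tilde r$ negligible. This contradicts Lemma~\ref{vol} for small $\tau$,
and Theorem~\ref{Th1} is proved. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
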